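\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\CA}{$C^*$-algebra}

\title{Tracial approximation and the MF property\\ for reduced group $C^*$-algebras}
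\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We turn tracial approximation by matrices into norm approximation for a class of non-nuclear \CA s. We show that every faithful hyperlinear trace on a unital separable UCT \CA\ is MF, provided that the identity correspondence can be moved to a coarse one in finitely many arbitrarily small steps. It follows that $C_r^*(\Gamma)$ is MF for all real and complex hyperbolic lattices, all subgroups of $GL_2(\overline{\Q})$, all braid groups, and all mapping class groups of genus at most two. No random matrices are used.
\end{abstract}

\section{Introduction}

MF algebras were introduced by Blackadar and Kirchberg \cite{BK} as the generalized inductive limits of finite dimensional \CA s. They are the separable \CA s which embed into some $\prod M_{k(n)}/\bigoplus M_{k(n)}$. Blackadar and Kirchberg asked whether every separable stably finite \CA\ is MF. In that generality the answer is negative, by \cite{MIP}. The most studied case of the question is that of a reduced group \CA\ $C_r^*(\Gamma)$. There one asks for matrices which almost satisfy the relations of $\Gamma$ and which reproduce all the norms of the regular representation (see the survey \cite{Ma}).

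For free groups this problem goes back to Voiculescu \cite{Vo93}. It was solved by Haagerup and Thorbj\o rnsen \cite{HT} by means of random matrices. For amenable groups it was solved by Tikuisis, White and Winter \cite{TWW}, who proved that faithful traces on separable nuclear UCT \CA s are quasidiagonal (see also \cite{Ga} and \cite{Sc1}). Later results build on one or both of these theorems. They cover semidirect products of amenable groups by free groups \cite{RaS}, certain amalgams of amenable groups \cite{Sc2}, limit groups \cite{LM}, groups which virtually embed into right-angled Artin groups \cite{MT}, and certain amalgams over separable subgroups \cite{GKMP}. In particular \cite{MT} covers the closed hyperbolic $3$-manifold groups and some arithmetic lattices of higher dimension. It cannot reach a cocompact lattice in $SU(n,1)$ for $n\ge2$, by \cite{Py}. To our knowledge the problem has been open for these lattices, for general lattices in $SO(n,1)$, for irreducible lattices such as $SL_2(\Z[1/p])$, and for general braid groups.

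In this paper we solve it for all of these groups. We show that $C_r^*(\Gamma)$ is MF if $\Gamma$ is a discrete subgroup of a finite product of groups $SO(n,1)$, $SU(n,1)$ and $SL_2(K)$, with $K$ a local field. The same holds for subgroups of $GL_2(\overline\Q)$, for braid groups, for mapping class groups of genus at most two, and for fundamental groups of hyperbolic surface bundles over surfaces (see Corollary \ref{Cexamples} below). These are instances of Theorem \ref{Tgroups}, which applies to every hyperlinear group in a large class. That theorem comes in turn from a non-nuclear version of the Tikuisis--White--Winter theorem: \emph{a faithful hyperlinear trace on a unital separable chain-nuclear \CA\ satisfying the UCT is MF} (Theorem \ref{Tmain}). Chain-nuclearity (Definition \ref{Dchain}) is a weakening of nuclearity. The trace is not assumed to be amenable, and the algebra is not assumed to be exact. The first point is essential, since the canonical trace of $C_r^*(\Gamma)$ is amenable only when $\Gamma$ is. Infinite groups with property (T) are outside the scope of the method (see Remark \ref{Rlimits}).

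Our approach resembles the view of tracial approximation taken by Fu and Lin \cite{FL}. They split the identity map into a well-behaved part and a remainder, which is small in the Cuntz order but not in norm. They then pass to a sequence algebra, where the well-behaved part becomes an exact algebraic object (\cite[Definition 3.1 and Proposition 3.10]{FL}). Norm properties such as quasidiagonality can be read off from that part (\cite[Proposition 4.2]{FL}). A hyperlinear trace gives a splitting of this kind, except that the two parts are separated by a positive contraction $g$ and not by a projection. Our task is to correct $g$ to a projection. In the sequence algebra the overlap $g-g^2$ gives a true $*$-homomorphism on the suspension. Hence $KK$-theory applies to it, although no completely positive lifting is available. The UCT yields the required projection after a second remainder has been added. We move this remainder along a chain of correspondences until it is coarse, and then use its smallness to absorb it into the large part. The errors made along the chain lie in orthogonal summands, so the length of the chain does not matter.

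Several ideas are borrowed. The use of the UCT in the trace-kernel extension is Schafhauser's \cite{Sc1}. The homomorphism on the suspension is the construction of Connes and Higson \cite{CH}. The successive quasicentral cut-offs are modelled on Voiculescu's proof of the homotopy invariance of quasidiagonality \cite{Vo91}, and Lemma \ref{Lroom} is an excision argument in the manner of \cite{MS}. Deformations of the trivial representation to the regular one were applied to non-invertible extensions by Thomsen \cite{Th}. Homotopies were used to pass from hyperlinear traces to MF traces, for instance on cones, by Shulman \cite{Sh}.

Section 2 fixes notation and states the standard results that we use. Section 3 introduces chain-nuclearity. Section 4 constructs the tracial approximation attached to a hyperlinear trace, and Section 5 converts it into a norm approximation. Section 6 verifies the hypotheses for a class of groups. Section 7 combines these results and gives examples.

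\section{Preliminary}

\begin{nota}
We write $a\approx_\ep b$ when $\|a-b\|<\ep$. Unital completely positive is abbreviated as u.c.p. Tensor products of \CA s are spatial, and a trace is a tracial state. The letters $\Gamma$, $\Lambda$ and $N$ stand for countable discrete groups, and their representations are unitary and act on separable Hilbert spaces. The left regular representation is $\lambda_\Gamma$, and $\lambda_\Gamma^\infty$ is its countably infinite multiple.
\end{nota}

\begin{nota}\label{NB}
Let $Q$ be the universal UHF algebra and let $\omega$ be a free ultrafilter on $\N$. Throughout, $B$ is the norm ultrapower $Q_\omega$, with its limit trace $\tr_\omega$. Put $J=\{x\in B:\tr_\omega(x^*x)=0\}$ and $M=B/J$. Then $M$ is the tracial ultrapower of the hyperfinite II$_1$ factor. It is a II$_1$ factor, and we denote its trace by $\tr_M$. The following standard facts are checked on representing sequences.

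(B1) $B$ has real rank zero, and projections of $M$ lift to projections of $B$.

(B2) If $p,q\in B$ are projections and $\tr_\omega(q)<\tr_\omega(p)$, then $q$ is equivalent to a subprojection of $p$.

(B3) If $p\in M_n(B)$ is a nonzero projection, then $pM_n(B)p\cong B$. If $(\tr_\omega\otimes\Tr)(p)=1$, the isomorphism carries $\tr_\omega\otimes\Tr$ to $\tr_\omega$.

(B4) $K_1(B)=0$, the group $K_0(B)$ is divisible, and $B$ has cancellation of projections. In particular $K_0(qBq)\to K_0(B)$ is injective for every projection $q\in B$.
\end{nota}

\begin{df}\label{DMF}
Let $A$ be a unital separable \CA\ with a trace $\tau$. The trace is \emph{hyperlinear} if $\tau=\tr_M\circ\varphi$ for a unital $*$-homomorphism $\varphi:A\to M$. It is \emph{MF} if there is a unital $*$-homomorphism
$$\pi:A\to\prod_nM_{k(n)}\Big/\bigoplus_nM_{k(n)}$$
such that $\tau(a)=\lim_n\tr(a_n)$ whenever $\{a_n\}$ represents $\pi(a)$. Here $\tr$ is the normalized trace.

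Suppose that $\tau$ is faithful and MF. Then $\pi$ remains injective on passing to any subsequence, so $\|a_n\|\to\|a\|$. Thus $\pi$ is a strict embedding in the sense of \cite{FL}, and $A$ is an MF algebra.

A group $\Gamma$ is \emph{hyperlinear} if the canonical trace of $C_r^*(\Gamma)$ is hyperlinear. This holds if $\Gamma$ is sofic, and in particular if its finitely generated subgroups are residually finite.
\end{df}

\begin{lem}\label{Llocal}
Let $A$ be a unital separable \CA\ with a trace $\tau$. Suppose that, for any finite set $\calF$ of unitaries of $A$ and any $\ep>0$, there is a u.c.p.~map $\psi:A\to B$ such that $\tr_\omega\circ\psi=\tau$ and $\psi(u)^*\psi(u)\approx_\ep1$ for all $u\in\calF$. Then $\tau$ is MF.
\end{lem}

\begin{proof}
Let $G$ be a countable group of unitaries whose $\Q[i]$-linear span $A_0$ is dense in $A$. Choose maps $\psi_n$ as in the statement with $\psi_n(u)^*\psi_n(u)\to1$ for all $u\in G$. By Stinespring's theorem,
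$$\|\psi_n(au)-\psi_n(a)\psi_n(u)\|\le\|a\|\,\|1-\psi_n(u)^*\psi_n(u)\|^{1/2}.$$
So $\{\psi_n\}$ is asymptotically multiplicative. Represent the images under $\psi_n$ of the first $n$ elements of $A_0$ by sequences in $Q$, select a suitable coordinate, and approximate in a unital matrix subalgebra of $Q$. This gives maps $\pi_n:A_0\to M_{k(n)}$ which are asymptotically $\Q[i]$-linear, multiplicative, $*$-preserving and unital, with $\limsup_n\|\pi_n(a)\|\le\|a\|$ and $\tr(\pi_n(a))\to\tau(a)$. The induced contractive homomorphism on $A_0$ extends to $A$.
\end{proof}

\begin{nota}\label{Ncorr}
Let $A$ and $C$ be unital \CA s, with $A$ separable. An \emph{$A$-$C$ correspondence} is a countably generated Hilbert $C$-module $X$ with a unital $*$-homomorphism $A\to\calL(X)$, which we suppress from the notation. Inner products are linear in the second variable. Compact operators are those of Hilbert module theory, and they are denoted by $\calK$. If $T$ is an adjointable map between correspondences and $a\in A$, put $[T,a]=Ta-aT$. For a unitary $u$ one has $\|[T^*,u]\|=\|[T,u]\|$.

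We use quasicentral approximate units of $\calK(X)$ in the following form. Let $\calF\subset A$ be finite, let $\ep>0$, and let $z_1,\dots,z_n$ be compact operators with domain $X$. Then there is a positive contraction $h\in\calK(X)$ such that $c=h^{1/2}$ and $d=(1-h)^{1/2}$ satisfy
\begin{equation}\label{Eqc}
\|[c,a]\|<\ep,\qquad\|[d,a]\|<\ep,\qquad\|z_jd\|<\ep\qquad(a\in\calF,\ 1\le j\le n).
\end{equation}
Note that $c$ and $1-d$ are compact, and that $c^2+d^2=1$.
\end{nota}

\begin{nota}\label{NKK}
A \emph{cycle} is an $A$-$C$ correspondence $X$ with a self-adjoint $G\in\calL(X)$ such that $G^2-1$ and all $[G,a]$ are compact. It is \emph{degenerate} if these operators are zero. A cycle has a class in $KK^1(A,C)$. We say that $A$ satisfies the UCT if it is $KK$-equivalent to a separable commutative \CA. We need two facts, neither of which requires nuclearity.

(K1) If the class of $(X,G)$ is zero, then there is a degenerate cycle $(Y,G')$ such that $G\oplus G'$ is joined to a degenerate cycle by a norm continuous path of cycles on $X\oplus Y$. See \cite{Sk} or \cite[Theorem 18.5.3]{Bl}. Non-unital actions are allowed there, and one removes them by compressing to the range of $1_A$.

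(K2) If $A$ satisfies the UCT and $K_*(C)$ is divisible, then an element of $KK^1(A,C)$ which induces the zero map $K_*(A)\to K_{*+1}(C)$ is zero \cite{RS}.
\end{nota}

The next lemma combines Glimm's lemma with excision.

\begin{lem}\label{Lexcise}
Let $A$ be a unital separable \CA, let $\varphi:A\to M$ be a unital embedding, and let $\alpha:A\to M_k$ be u.c.p. For any finite subset $\calF\subset A$ and any $\ep>0$, there are a nonzero projection $r\in M$ and $t_1,\dots,t_k\in Mr$ such that
$$t_i^*\varphi(a)t_j\approx_\ep\alpha(a)_{ij}\,r\qquad(a\in\calF,\ 1\le i,j\le k).$$
\end{lem}

\begin{proof}
Let $\rho$ be a pure state of $M$. Since $M$ is simple, unital and infinite dimensional, the GNS representation of $\rho$ is faithful and its image contains no nonzero compact operator. The same is then true of its restriction to $\varphi(A)$ on a suitable separable invariant subspace. By Glimm's lemma (\cite[Proposition 1.7.1]{BO}), $\alpha$ is a pointwise limit of compressions of this representation. So there are $x_1,\dots,x_k\in M$ with $\rho(x_i^*\varphi(a)x_j)\approx_{\ep/2}\alpha(a)_{ij}$ for $a\in\calF$.

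By excision (\cite[Theorem 1.4.10]{BO}), there is $e\in M_+$ of norm one such that $eye\approx_{\ep/8}\rho(y)e^2$ for each of the finitely many elements $y=x_i^*\varphi(a)x_j$. Let $r=\chi_{[1/2,1]}(e)$. Since $r=ew$ with $\|w\|\le2$, we have $ryr\approx_{\ep/2}\rho(y)r$. Put $t_j=x_jr$.
\end{proof}

\section{Chain-nuclear \CA s}

\begin{df}\label{Dchain}
Let $A$ be a unital separable \CA, let $\calF\subset A$ be finite and let $\ep>0$. For $A$-$A$ correspondences $E$ and $E'$, write $E\prec_{\calF,\ep}E'$ if there is an adjointable isometry $V:E\to E'$ with $\|[V,a]\|<\ep$ for all $a\in\calF$. A correspondence is \emph{coarse} if it has the form $H\otimes A$, with $A$ acting on the left through a unital representation on the separable Hilbert space $H$.

We say that $A$ is \emph{chain-nuclear} if, for any $\calF$ and $\ep$, there are $m\in\N$ and correspondences
$$A=E_0\prec_{\calF,\ep}E_1\prec_{\calF,\ep}\cdots\prec_{\calF,\ep}E_m$$
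such that $E_m$ is coarse. No bound on $m$ is imposed.
\end{df}

\begin{rem}\label{Rgen}
For an isometry $V$, the map $a\mapsto[V,a]$ is linear, satisfies the Leibniz rule, and has norm at most $2$. So it suffices to test finite subsets $\calF$ of a self-adjoint generating set of $A$.
\end{rem}

\begin{df}
For representations $\sigma$ and $\sigma'$ of $\Gamma$ and a finite set $\calF\subset\Gamma$, write $\sigma\prec_{\calF,\ep}\sigma'$ if there is an isometry $V$ with $V\sigma(s)\approx_\ep\sigma'(s)V$ for all $s\in\calF$. We say that $\Gamma$ is \emph{chain-amenable} if, for any $\calF$ and $\ep$, there is a finite chain
$$1_\Gamma=\sigma_0\prec_{\calF,\ep}\sigma_1\prec_{\calF,\ep}\cdots\prec_{\calF,\ep}\sigma_m=\lambda_\Gamma^\infty.$$
Amenability is the case in which $m=1$ always suffices.
\end{df}

\begin{prop}\label{Pcrossed}
Let $\Gamma$ be a chain-amenable group acting on a unital separable nuclear \CA\ $D$. Then $A=D\rtimes_r\Gamma$ is chain-nuclear. In particular $D$ and $C_r^*(\Gamma)$ are chain-nuclear.
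\end{prop}

\begin{proof}
Let $u_s\in A$ be the canonical unitaries. For a representation $\sigma$ of $\Gamma$ on $H$, put $E_\sigma=H\otimes A$. Let $x\in D$ act as $1\otimes x$, and let $u_s$ act as $\sigma(s)\otimes u_s$. By Fell's absorption principle, this defines an action of the reduced crossed product. For the trivial representation we get the correspondence $A$. If $V$ witnesses $\sigma\prec_{\calF,\ep}\sigma'$, then $V\otimes1$ commutes with $D$, and $\|[V\otimes1,u_s]\|<\ep$ for $s\in\calF$. By Remark \ref{Rgen}, it remains to pass from $E_{\lambda_\Gamma^\infty}$ to a coarse correspondence.

The unitary $\delta_t\otimes a\mapsto\delta_t\otimes u_t^*a$ identifies $E_{\lambda_\Gamma}$ with $(\ell^2(\Gamma)\otimes D)\otimes_DA$, where $A$ acts on $\ell^2(\Gamma)\otimes D$ by the regular representation. Let $\rho$ be a faithful unital representation of $A$ of infinite multiplicity on a separable Hilbert space $H$. Since $D$ is nuclear, Kasparov's theorem \cite[Theorem 6]{Ka} states that $\rho\otimes1$ on $H\otimes D$ is approximately unitarily equivalent to its direct sum with any unital representation of $A$ on $\ell^2\otimes D$. So there are adjointable isometries $\ell^2\otimes\ell^2(\Gamma)\otimes D\to H\otimes D$ whose commutators with a given finite subset of $A$ are arbitrarily small. Tensoring these with $A$ over $D$ gives the last step of the chain.
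\end{proof}

\section{Tracial approximation from a hyperlinear trace}

In this section $A$ is a unital separable \CA\ and $\varphi:A\to M$ is a unital embedding. Fix a separable $C^*$-subalgebra $B_0\subset B$ which contains $1$ and whose image in $M$ is $\varphi(A)$. For $a\in A$, let $\tilde a\in B_0$ be a lift of $\varphi(a)$.

\begin{lem}\label{Lcut}
There are a positive contraction $g\in B$ and a nonzero projection $q\in J$ such that

{\rm(1)} $g$ commutes with $B_0$ and $g(B_0\cap J)=\{0\}$, and

{\rm(2)} $g(1-q)=1-q$.
\end{lem}

\begin{proof}
A quasicentral approximate unit of $B_0\cap J$ and a diagonal argument give a positive contraction $e\in J\cap B_0'$ with $ex=x$ for all $x\in B_0\cap J$ (see \cite[Proposition 4.6]{KR}). Put $g=1-(2e-1)_+$. Then (1) holds.

Represent $e$ by positive contractions $e_n\in Q$ with finite spectrum. Let $q_n=\chi_{[1/2,1]}(e_n)$ if this is nonzero, and otherwise let $q_n$ be a projection of trace $1/n$. Then $\tr(q_n)\le2\tr(e_n)+1/n$. So $\{q_n\}$ defines a nonzero projection $q\in J$, and (2) holds.
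\end{proof}

\begin{nota}\label{NX}
Put
$$X=\overline{gB},\qquad X_0=\overline{(g-g^2)B},\qquad C=qBq.$$
By (1) of Lemma \ref{Lcut}, left multiplication by $B_0$ preserves $X$ and $X_0$, and $B_0\cap J$ acts on them as zero. So $a\cdot x=\tilde ax$ makes $X$ and $X_0$ into $A$-$B$ correspondences. We stress that this action is exactly multiplicative. Left multiplication by $g$ is a compact operator on $X$ which commutes with $A$. By (2), we have $g-g^2\in C$, $X_0\subset qB$ and $(1-q)B\subset X$.

An $A$-$B$ correspondence is \emph{small} if it has the form $Y_C\otimes_CqB$ for an $A$-$C$ correspondence $Y_C$. If $Y$ is small, then so is $E\otimes_AY$ for every $A$-$A$ correspondence $E$. By Kasparov's stabilization theorem, a small correspondence $Y$ is a direct summand of $\ell^2\otimes qB$ as a Hilbert $B$-module. In particular $Y\otimes_BM=0$.
\end{nota}

We first correct $g$ to a projection. The price is the identity operator of a small correspondence, which need not be compact.

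\begin{lem}\label{Lindex}
Suppose that $A$ satisfies the UCT. Then there are small correspondences $Y'$ and $Y$ with the following property. For any finite subset $\calF\subset A$ and any $\ep>0$, there is a projection $P\in\calL(X\oplus Y'\oplus Y)$ such that

{\rm(1)} $P-(g\oplus0\oplus1)$ is compact,

{\rm(2)} $\|[P,a]\|<\ep$ for all $a\in\calF$, and

{\rm(3)} $Px=x$ for all $x\in(1-q)B\subset X$.
\end{lem}

\begin{proof}
By Lemma \ref{Lcut}, the formula $f\otimes a\mapsto f(g)\tilde a$ defines a $*$-homomorphism $C_0((0,1])\otimes A\to B$. Put $SA=C_0((0,1))\otimes A$. The restriction to $SA$ takes values in $C$, and we denote it by $\theta:SA\to C$. As a map into $B$, it factors through the cone, so it vanishes on $K$-theory. By (B3) and (B4), $K_1(C)=0$, the group $K_0(C)$ is divisible, and $K_0(C)\to K_0(B)$ is injective. Hence $\theta_*:K_*(SA)\to K_*(C)$ is zero.

Let $X_C=\overline{(g-g^2)C}$. The cycle $(X_C,2g-1)$ is the image under $\theta$ of the Kasparov $A$-$SA$ module $(SA,2t-1)$, where $t$ is the coordinate on $(0,1)$. So it induces the zero map on $K$-theory. By (K2), its class in $KK^1(A,C)$ is zero.

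Apply (K1), split the added degenerate cycle into the two eigenspaces of its symmetry, and tensor with $qB$ over $C$. Note that $X_C\otimes_CqB=X_0$, and that compact operators stay compact because $C=\calK(qB)$. We obtain small correspondences $Y_-$ and $Y$, and a norm continuous path of cycles on $Z=X_0\oplus Y_-\oplus Y$ from $2(g\oplus0\oplus1)-1$ to $2p_0-1$, where $p_0$ is a projection which commutes with $A$. Let
$$\mathcal D=\{T\in\calL(Z):[T,a]\in\calK(Z)\text{ for all }a\in A\}.$$
The images of $g\oplus0\oplus1$ and $p_0$ in $\mathcal D/\calK(Z)$ are homotopic projections. So they are conjugate by a unitary in the identity component, which lifts to a unitary $U\in\mathcal D$. Thus $Up_0U^*-(g\oplus0\oplus1)$ is compact.

Choose $c,d\in\calL(Z)$ as in \eqref{Eqc}, for the set $\calF\cup\calF^*$, the tolerance $\ep/6$, and the compact operators $[U,a]$ with $a\in\calF\cup\calF^*$. Define an isometry
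$$R:Z\to Z\oplus Z,\qquad Rx=(Udx,\,cx).$$
Since $[Ud,a]=U[d,a]+[U,a]d$, we have $\|[R,a]\|<\ep/2$ for these $a$. So the projection $P_0=Rp_0R^*$ satisfies $\|[P_0,a]\|<\ep$ for $a\in\calF$. Put $Y'=Y_-\oplus Z$, so that $Z\oplus Z=X_0\oplus Y'\oplus Y$. Since $R$ is a compact perturbation of $x\mapsto(Ux,0)$, the operator $z_0=P_0-(g\oplus0\oplus1)$ on this module is compact.

It remains to replace $X_0$ by $X$. The inclusion of modules induces an embedding
$$j:\calK(X_0\oplus Y'\oplus Y)\to\calK(X\oplus Y'\oplus Y),$$
which sends each operator $x\langle y,\cdot\rangle$ to the operator with the same formula. It respects left and right multiplication by $A$ and by $g\oplus0\oplus1$, and it sends $g-g^2$ to $g-g^2$. Put $P=(g\oplus0\oplus1)+j(z_0)$. Then $P^2-P=j(P_0^2-P_0)=0$ and $[P,a]=j([P_0,a])$. This gives (1) and (2). Finally $(1-q)B$ is orthogonal to $X_0$, so $j(z_0)$ vanishes on it, while $g$ acts on it as the identity. This gives (3).
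\end{proof}

We next show that the large part $(1-q)B$ has room for any compact piece of a small correspondence of coarse type.

\begin{lem}\label{Lroom}
Let $Y$ be small, and let $\rho$ be a unital representation of $A$ on a separable Hilbert space $H$. Let $A$ act on $H\otimes Y$ by $\rho\otimes1$. For any contraction $c\in\calK(H\otimes Y)$, any finite subset $\calF$ of the unit ball of $A$ and any $\ep>0$, there is a compact operator $S:H\otimes Y\to X$ with range in $(1-q)B$ such that
$$S^*aS\approx_\ep c^*ac\qquad\text{for all }a\in\calF.$$
\end{lem}

\begin{proof}
Put $H'=H\otimes\ell^2$ and $\rho'=\rho\otimes1$. Then $H\otimes Y$ is an $A$-invariant direct summand of $H'\otimes qB$, and we view $c$ as a compact operator into this module. Choose a nonzero finite rank projection $f$ on $H'$ with $(f\otimes1)c\approx_{\ep/4}c$. Let $\xi_1,\dots,\xi_k$ be an orthonormal basis of $fH'$. Put $\alpha(a)_{ij}=\langle\xi_i,\rho'(a)\xi_j\rangle$ and $\delta=\ep/(2k^2)$.

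Let $r$ and $t_1,\dots,t_k$ be given by Lemma \ref{Lexcise} for $\alpha$, $\calF$ and $\delta$. Lift $r$ to a projection $\tilde r\in B$. Since $q\in J$, we may lift $t_j$ to $\tilde t_j\in(1-q)B\tilde r$. The finitely many elements
$$y_{a,i,j}=\tilde t_i^{\,*}\,\tilde a\,\tilde t_j-\alpha(a)_{ij}\tilde r\in\tilde rB\tilde r\qquad(a\in\calF)$$
have norm less than $\delta$ modulo $J$. By (B1), $\tilde rJ\tilde r$ has an approximate unit of projections. So there is a projection $e\in\tilde rJ\tilde r$ with $\|(\tilde r-e)y_{a,i,j}(\tilde r-e)\|<\delta$ for all of them. We have $\tr_\omega(\tilde r-e)=\tr_M(r)>0=\tr_\omega(q)$. By (B2), there is $v\in B$ with $v^*v=q$ and $vv^*\le\tilde r-e$. The elements $s_j=\tilde t_jv\in(1-q)Bq$ satisfy
$$s_i^*\,\tilde a\,s_j\approx_\delta\alpha(a)_{ij}\,q.$$
Define a compact operator $s:H'\otimes qB\to X$ by $s(\xi\otimes b)=\sum_j\langle\xi_j,\xi\rangle s_jb$. Its range lies in $(1-q)B$, and $s^*as\approx_{\ep/2}f\rho'(a)f\otimes1$ for $a\in\calF$. Put $S=sc$.
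\end{proof}

\section{A criterion for hyperlinear traces to be MF}

\begin{thm}\label{Tmain}
Let $A$ be a unital separable chain-nuclear \CA\ which satisfies the UCT. Then every faithful hyperlinear trace $\tau$ on $A$ is MF. In particular, if $A$ has such a trace, then $A$ is an MF algebra.
\end{thm}

\begin{proof}
Write $\tau=\tr_M\circ\varphi$. Since $\tau$ is faithful, $\varphi$ is an embedding, and we use the notation of Section 4. Let $\calF$ be a finite set of unitaries of $A$ and let $0<\ep<1/100$. We will construct a map $\psi$ as in Lemma \ref{Llocal}.

Let $Y'$, $Y$ and $P$ be given by Lemma \ref{Lindex} for $\calF$ and $\ep$. Let $z$ be the restriction of $P-1$ to $Y$. By (1) of that lemma, $z$ is compact.

Choose a chain $E_0,\dots,E_m$ for $\calF$ and $\ep$ as in Definition \ref{Dchain}, with $E_m=H\otimes A$. Put $Y_i=E_i\otimes_AY$. These correspondences are small. We have $Y_0=Y$ and $Y_m=H\otimes Y$, where $A$ acts on $H$ only. The isometries of the chain induce adjointable isometries $V_i:Y_i\to Y_{i+1}$ with
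$$\|[V_i,u]\|<\ep\qquad(u\in\calF,\ 0\le i<m).$$

Using \eqref{Eqc}, choose $c_i=h_i^{1/2}$ and $d_i=(1-h_i)^{1/2}$ on $Y_i$, in the order $i=0,1,\dots,m$, such that
\begin{align}
&\|[c_i,u]\|<\ep\quad\text{and}\quad\|[d_i,u]\|<\ep&&(u\in\calF,\ 0\le i\le m),\label{E1}\\
&\|zd_0\|<\ep\quad\text{and}\quad\|d_{i+1}V_ic_i\|<\ep&&(0\le i<m).\label{E2}
\end{align}
This is possible because $(V_ic_i)^*$ is a compact operator with domain $Y_{i+1}$.

By Lemma \ref{Lroom}, there is a compact operator $S:Y_m\to X$, with range in $(1-q)B$, such that
\begin{equation}\label{E3}
S^*aS\approx_{\ep^2}c_mac_m\qquad(a\in\calF\cup\calF^*\cup\{1\}).
\end{equation}
For $u\in\calF$ it follows that
$$[S,u]^*[S,u]=u^*(S^*S)u-u^*(S^*uS)-(S^*u^*S)u+S^*S\approx_{4\ep^2}[c_m,u]^*[c_m,u].$$
So $\|[S,u]\|<3\ep$ by \eqref{E1}.

Put
$$\calY=Y_0\oplus\cdots\oplus Y_m,\qquad\calX=X\oplus Y'\oplus\calY,\qquad\tilde P=P\oplus1_{Y_1}\oplus\cdots\oplus1_{Y_m}\in\calL(\calX),$$
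and let $\iota:\calY\to\calX$ be the inclusion. Define $W_1,W_2:\calY\to\calX$ as follows. The operator $W_1$ maps $Y_i$ to $Y_i$ by $d_i$. The operator $W_2$ maps $Y_i$ to $Y_{i+1}$ by $V_ic_i$ if $i<m$, and maps $Y_m$ to $X$ by $S$. Each of $W_1$, $W_2$ and $W_1^*W_2$ sends distinct summands into distinct summands. For an operator of this form, the norm and the norms of the commutators with $A$ are the maxima of those of its components. This is why $m$ does not appear in the estimates which follow.

Put $W=W_1+W_2$. For $u\in\calF$ we have $\|[W_1,u]\|<\ep$ and $\|[W_2,u]\|<3\ep$. So
\begin{equation}\label{E4}
\|[W,u]\|<4\ep.
\end{equation}
By \eqref{E3}, $W_1^*W_1+W_2^*W_2\approx_{\ep^2}1$. By \eqref{E2}, $\|W_1^*W_2\|<\ep$. So
\begin{equation}\label{E5}
\|W^*W-1\|<3\ep\qquad\text{and}\qquad\|W\|\le2.
\end{equation}
The projection $\tilde P$ is the identity on $Y_1,\dots,Y_m$, and also on $(1-q)B$ by (3) of Lemma \ref{Lindex}. So $\tilde PW-W$ is $zd_0$ on $Y_0$ and is zero on the other summands. Hence
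\begin{equation}\label{E6}
\|\tilde PW-W\|<\ep.
\end{equation}

Now define
$$T=\tilde P-WW^*\in\calL(\calX).$$
The operator $W-\iota$ is compact, since the $c_i$, the $1-d_i$ and $S$ are compact. The operator $\tilde P-\iota\iota^*$ is compact by (1) of Lemma \ref{Lindex}, since $g\in\calK(X)$. Therefore $T$ is compact. Moreover
$$T^2-T=(W-\tilde PW)W^*+W(W-\tilde PW)^*+W(W^*W-1)W^*.$$
By \eqref{E5} and \eqref{E6}, $\|T^2-T\|<16\ep<1/4$. So $p=\chi_{(1/2,\infty)}(T)$ is a compact projection, and $\|p-T\|<32\ep$. By \eqref{E4} and (2) of Lemma \ref{Lindex}, $\|[T,u]\|<17\ep$ for $u\in\calF$. Thus
\begin{equation}\label{E7}
\|[p,u]\|<81\ep\qquad(u\in\calF).
\end{equation}

It remains to compute the trace. Since $Y'$ and $\calY$ are small and $g$ maps to $1\in M$, we have $\calX\otimes_BM=M$. Let $\kappa:\calL(\calX)\to M$ be the induced $*$-homomorphism. Then $\kappa(a)=\varphi(a)$ for $a\in A$, and $\kappa(WW^*)=0$. Also $\kappa(\tilde P)=1$, because $\tilde P$ fixes the vector $1-q\in X$. So $\kappa(p)=\kappa(T)=1$.

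As $p$ is compact, $p\calX\cong p'B^n$ for a projection $p'\in M_n(B)$. Thus $p\calL(\calX)p\cong p'M_n(B)p'$. Tensoring the module isomorphism with $M$ gives a partial isometry over $M$ between $1_M$ and the image of $p'$. It conjugates $\kappa$ to the quotient map on $p'M_n(B)p'$. Hence $\tr_\omega\otimes\Tr$ corresponds to $\tr_M\circ\kappa$, and in particular $(\tr_\omega\otimes\Tr)(p')=1$. By (B3), we may identify $p\calL(\calX)p$ with $B$ so that $\tr_M\circ\kappa$ becomes $\tr_\omega$.

Define a u.c.p.~map $\psi:A\to B$ by $\psi(a)=pap$. Then $\tr_\omega\circ\psi=\tr_M\circ\varphi=\tau$. By \eqref{E7},
$$\|1-\psi(u)^*\psi(u)\|=\|(1-p)up\|^2<(81\ep)^2\qquad(u\in\calF).$$
The theorem now follows from Lemma \ref{Llocal}.
\end{proof}

\begin{rem}
A unital separable nuclear \CA\ is chain-nuclear by Proposition \ref{Pcrossed}. Its traces are hyperlinear by Connes' theorem, and its MF traces are quasidiagonal by the Choi--Effros lifting theorem. So the nuclear case of Theorem \ref{Tmain} is the theorem of \cite{TWW}.
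\end{rem}

\section{Chain-amenable groups}

\begin{df}
A group $\Gamma$ has the \emph{summable Haagerup property} if, for any finite subset $\calF\subset\Gamma$ and any $\ep>0$, there are $p<\infty$ and a positive definite function $f\in\ell^p(\Gamma)$ such that $f(1)=1$ and $|1-f(s)|<\ep$ for all $s\in\calF$. The exponent $p$ may depend on $\calF$ and $\ep$.
\end{df}

This implies the Haagerup property \cite{CCJJV}. Amenable groups have it, with $f$ finitely supported. It passes to subgroups by restriction, and to increasing unions by extending $f$ by zero.

\begin{lem}\label{Lgeom}
Let $Z$ be a finite product of real hyperbolic spaces, complex hyperbolic spaces, and CAT(0) cube complexes of bounded valence (for example, trees of bounded valence). Suppose that $\Gamma$ acts on each factor, by isometries or by cubical automorphisms respectively, and that the action on $Z$ is proper. Then $\Gamma$ has the summable Haagerup property.
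\end{lem}

\begin{proof}
Replace each cube complex by its vertex set with the edge-path metric, and let $d$ be the sum of the metrics of the factors. Each of these metrics is a conditionally negative definite kernel (\cite{FH}, \cite{Ha} and \cite{NR}). Fix $o\in Z$. By Schoenberg's theorem, $f_t(s)=e^{-t\,d(so,o)}$ is positive definite for $t>0$. Moreover $f_t\to1$ pointwise as $t\to0$.

By properness, $o$ has finite stabilizer and its orbit is uniformly discrete. Give $Z$ the product of the Riemannian and counting measures. This measure is invariant, and balls grow at most exponentially. A packing argument gives constants $L$ and $\beta$ with $\#\{s:d(so,o)\le R\}\le Le^{\beta R}$ for all $R$. So $f_t\in\ell^p(\Gamma)$ whenever $pt>\beta$.
\end{proof}

\begin{df}\label{DG}
Denote by $\calG$ the class of groups $\Gamma$ which have a series
$$1=N_0\subset N_1\subset\cdots\subset N_r=\Gamma$$
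of normal subgroups of $\Gamma$ such that every $N_i/N_{i-1}$ has the summable Haagerup property, and $N_i/N_{i-1}$ is exact for $i\ge2$.
\end{df}

We recall from \cite[Chapter 5]{BO} that amenable groups and hyperbolic groups are exact, and that exactness passes to extensions. If $\Lambda$ is exact, then it acts amenably on its Stone--\v Cech compactification. This means that, for any finite $\calF\subset\Lambda$ and any $\ep>0$, there are a finite set $K\subset\Lambda$ and unit vectors $\mu_x\in\ell^2(K)\subset\ell^2(\Lambda)$, for $x\in\Lambda$, such that
\begin{equation}\label{Eexact}
\|\lambda_\Lambda(s)\mu_x-\mu_{sx}\|\le\ep/3\qquad(s\in\calF,\ x\in\Lambda).
\end{equation}
The next proof combines this with the tensor power trick familiar from \cite{CHH}.

\begin{prop}\label{Pchain}
Every group in $\calG$ is chain-amenable.
\end{prop}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Put $N=N_1$ and $\Lambda=\Gamma/N$, and write $\bar s$ for the image of $s\in\Gamma$ in $\Lambda$. The group $\Lambda$ is exact, and it is chain-amenable by induction. Fix a finite set $\calF\subset\Gamma$ and $\ep>0$. Pulling back a chain for $\Lambda$, we get a chain of representations of $\Gamma$ from $1_\Gamma$ to $\lambda_\Lambda^\infty$. So, after taking infinite multiples, it suffices to find a chain from $\lambda_\Lambda$ to a subrepresentation of $\lambda_\Gamma^\infty$.

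Choose $K$ and $\mu_x$ as in \eqref{Eexact} for the image of $\calF$. Let $\gamma:\Lambda\to\Gamma$ be a set-theoretic section, and put
$$\calF'=\{\gamma(\bar sy)^{-1}s\gamma(y):s\in\calF,\ y\in K\}\subset N.$$
By the summable Haagerup property, $N$ has a representation $\sigma$ with a cyclic unit vector $\Omega$ such that $\|\sigma(n)\Omega-\Omega\|\le\ep/3$ for $n\in\calF'$, and such that $f(n)=\langle\Omega,\sigma(n)\Omega\rangle$ lies in $\ell^k(N)$ for some $k\in\N$.

Let $\Sigma=\mathrm{Ind}_N^\Gamma\sigma$. Its space is the orthogonal sum of the subspaces $\Sigma(\gamma(y))H_\sigma$, for $y\in\Lambda$. Define an isometry $I:\ell^2(\Lambda)\to H_\Sigma$ by $I\delta_y=\Sigma(\gamma(y))\Omega$, and put $\zeta_x=I\mu_x$. For $s\in\calF$ and $y\in K$, the vector $\Sigma(s)I\delta_y-I\delta_{\bar sy}$ has norm at most $\ep/3$ and lies in the summand indexed by $\bar sy$. Therefore $\|\Sigma(s)\zeta_x-I\lambda_\Lambda(\bar s)\mu_x\|\le\ep/3$. With \eqref{Eexact}, this gives
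$$\|\Sigma(s)\zeta_x-\zeta_{\bar sx}\|\le2\ep/3\qquad(s\in\calF,\ x\in\Lambda).$$
So the isometry $\delta_x\mapsto\delta_x\otimes\zeta_x$ witnesses $\lambda_\Lambda\prec_{\calF,\ep}\lambda_\Lambda\otimes\Sigma$. Tensoring it with powers of $\Sigma$, we obtain
$$\lambda_\Lambda\prec_{\calF,\ep}\lambda_\Lambda\otimes\Sigma\prec_{\calF,\ep}\cdots\prec_{\calF,\ep}\lambda_\Lambda\otimes\Sigma^{\otimes k}\cong\mathrm{Ind}_N^\Gamma\big(\Sigma^{\otimes k}|_N\big).$$

The vectors $\Sigma(s_1)\Omega\otimes\cdots\otimes\Sigma(s_k)\Omega$, with $s_j\in\Gamma$, span a dense subspace of $H_\Sigma^{\otimes k}$. The positive definite function on $N$ defined by such a vector is $n\mapsto\prod_jf(s_j^{-1}ns_j)$. By H\"older's inequality it lies in $\ell^1(N)$, so its cyclic representation is contained in $\lambda_N$. It follows that $\Sigma^{\otimes k}|_N$ is contained in $\lambda_N^\infty$. Hence the induced representation is contained in $\lambda_\Gamma^\infty$.
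\end{proof}

For the UCT we use the following consequence of the Higson--Kasparov theorem \cite{HK}, due to Meyer and Nest (\cite[Sections 8 and 9]{MN}).

\begin{thm}\label{TMN}
Let $\Lambda$ be a group with the Haagerup property which acts on a separable \CA\ $D$. If $D\rtimes K$ satisfies the UCT for every finite subgroup $K\subset\Lambda$, then $D\rtimes_r\Lambda$ satisfies the UCT.
\end{thm}

\begin{cor}\label{CUCT}
Suppose that $\Gamma$ has a series $1=N_0\subset\cdots\subset N_r=\Gamma$ of normal subgroups whose factors have the Haagerup property. Then $C_r^*(\Gamma)$ satisfies the UCT.
\end{cor}

\begin{proof}
For $r=1$, take $D=\C$ in Theorem \ref{TMN}. For $r\ge2$, put $\Lambda=\Gamma/N_{r-1}$ and $D=c_0(\Lambda)\rtimes_r\Gamma$, and let $\Lambda$ act on $D$ by right translation. Then $D\rtimes_r\Lambda\cong\calK(\ell^2(\Lambda))\otimes C_r^*(\Gamma)$.

Let $K\subset\Lambda$ be a finite subgroup, with preimage $\Gamma_K\subset\Gamma$. Then $D\rtimes K$ is Morita equivalent to $c_0(\Lambda/K)\rtimes_r\Gamma$, and hence to $C_r^*(\Gamma_K)$. The Haagerup property passes to overgroups of finite index \cite[Chapter 6]{CCJJV}. So $N_0\subset\cdots\subset N_{r-2}\subset\Gamma_K$ is a shorter series of the same kind. By induction $D\rtimes K$ satisfies the UCT, and Theorem \ref{TMN} applies.
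\end{proof}

\section{Reduced group \CA s which are MF}

\begin{thm}\label{Tgroups}
Let $\Gamma$ be a group with a subgroup of finite index in $\calG$. Then the following are equivalent:

{\rm(1)} $\Gamma$ is hyperlinear,

{\rm(2)} the canonical trace of $C_r^*(\Gamma)$ is MF, and

{\rm(3)} there are maps $\pi_n:\Gamma\to U(k(n))$ such that $\|\pi_n(st)-\pi_n(s)\pi_n(t)\|\to0$ for all $s,t\in\Gamma$, $\tr(\pi_n(s))\to0$ for all $s\ne1$, and
$$\Big\|\sum_sc_s\pi_n(s)\Big\|\longrightarrow\Big\|\sum_sc_s\lambda_\Gamma(s)\Big\|$$
for every finitely supported family of scalars $\{c_s\}$.

\noindent When these conditions hold, $C_r^*(\Gamma)$ is MF.
\end{thm}

\begin{proof}
Assume (1), and let $\Gamma_0\in\calG$ have index $n$ in $\Gamma$. The algebra $C_r^*(\Gamma_0)$ is chain-nuclear by Propositions \ref{Pchain} and \ref{Pcrossed}. It satisfies the UCT by Corollary \ref{CUCT}. Its canonical trace is faithful and hyperlinear, hence MF by Theorem \ref{Tmain}. A choice of coset representatives gives a trace-preserving unital embedding $C_r^*(\Gamma)\to M_n(C_r^*(\Gamma_0))$. This proves (2).

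For (2) $\Rightarrow$ (3), lift the images of the canonical unitaries under the strict embedding of Definition \ref{DMF} to sequences of unitaries. For (3) $\Rightarrow$ (1), embed each $M_{k(n)}$ unitally into $Q$ and pass to $M$.
\end{proof}

\begin{cor}\label{Cexamples}
The algebra $C_r^*(\Gamma)$ is MF, and {\rm(3)} of Theorem \ref{Tgroups} holds, for the following groups and all their subgroups:

{\rm(1)} discrete subgroups of a finite product $G_1\times\cdots\times G_l$, where each $G_i$ is $SO(n,1)$, $SU(n,1)$, the isometry group of a real or complex hyperbolic space, or $SL_2(K)$ for a local field $K$,

{\rm(2)} $GL_2(\overline\Q)$,

{\rm(3)} the braid groups, and the mapping class groups of orientable surfaces of genus at most two with finitely many punctures,

{\rm(4)} extensions $1\to N\to\Gamma\to\Lambda\to1$, where $N$ is a free group of finite rank at least two or a closed hyperbolic surface group, and $\Lambda$ is a free group or a closed surface group, and

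{\rm(5)} hyperlinear groups which act properly on a CAT(0) cube complex of bounded valence.
\end{cor}

\begin{proof}
The conclusions pass to subgroups. So it suffices to check that each listed group is hyperlinear and has a subgroup of finite index in $\calG$.

For (1), each $G_i$ acts properly on a real or complex hyperbolic space or on a regular locally finite tree. So Lemma \ref{Lgeom} applies. A finitely generated subgroup lies in a product of finitely generated linear groups, so it is residually finite by Malcev's theorem.

For (2), a finitely generated subgroup of $SL_2(\overline\Q)$ has its entries in the ring of $S$-integers of a number field $K$, for a finite set $S$ of places containing the archimedean ones. It is then discrete in $\prod_{v\in S}SL_2(K_v)$. By Lemma \ref{Lgeom} and passage to increasing unions, $SL_2(\overline\Q)$ has the summable Haagerup property. The quotient $GL_2(\overline\Q)/SL_2(\overline\Q)$ is abelian, so $GL_2(\overline\Q)\in\calG$. Hyperlinearity follows again from Malcev's theorem.

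For (3), we refer to \cite{FM} for the facts used. All these groups are residually finite. Free groups, surface groups and $SL_2(\Z)$ are exact, and they have the summable Haagerup property. Forgetting the strands one at a time gives a normal series of the pure braid group with free factors. Likewise, forgetting punctures and using the Birman exact sequence gives a normal series of the pure mapping class group. Its factors are free groups or surface groups, except for the last one. The last factor is trivial in genus zero, is $SL_2(\Z)$ in genus one, and is the mapping class group of the closed surface in genus two. By the Birman--Hilden theorem, this last group maps onto the mapping class group of the sphere with six punctures, with kernel $\Z/2$. The preimage of the pure mapping class group of that sphere has finite index, and it lies in $\calG$ by the case of genus zero.

For (4), we have $\Gamma\in\calG$. Since $N$ has trivial centre, $\Gamma$ embeds into $\mathrm{Aut}(N)\times\Lambda$. This group is residually finite, by Baumslag's theorem on automorphism groups of finitely generated residually finite groups.

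Finally, (5) follows from Lemma \ref{Lgeom}.
\end{proof}

\begin{cor}
If $\Gamma$ is a non-amenable group as in Corollary \ref{Cexamples}, then the semigroup $\mathrm{Ext}(C_r^*(\Gamma))$ is not a group.
\end{cor}

\begin{proof}
The deduction is the one made in \cite{HT} for free groups. A separable MF algebra whose $\mathrm{Ext}$ semigroup is a group is quasidiagonal. By Rosenberg's theorem (\cite[Corollary 7.1.17]{BO}), $C_r^*(\Gamma)$ is not quasidiagonal.
\end{proof}

\begin{cor}
Let $\Gamma$ be a group with the summable Haagerup property which acts on a compact metrizable space $Z$. Suppose that there is an invariant probability measure $\mu$ of full support such that $L^\infty(Z,\mu)\rtimes\Gamma$ has a trace-preserving embedding into $M$. Then $C(Z)\rtimes_r\Gamma$ is MF.
\end{cor}

\begin{proof}
The measure $\mu$ induces a faithful hyperlinear trace. The crossed product is chain-nuclear by Propositions \ref{Pchain} and \ref{Pcrossed}. It satisfies the UCT by Theorem \ref{TMN}, since $C(Z)\rtimes K$ is of type I for finite $K$. Now apply Theorem \ref{Tmain}.
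\end{proof}

\begin{rem}\label{Rlimits}
(1) An infinite group with property (T) is not chain-amenable. Indeed, for a Kazhdan pair $(\calF,\ep)$, the existence of a nonzero invariant vector passes along each step $\prec_{\calF,\ep}$. So our results say nothing about $C_r^*(SL_3(\Z))$ or about lattices in $Sp(n,1)$ for $n\ge2$. We also do not know whether every group with the Haagerup property is chain-amenable.

(2) The maps $\pi_n$ in Theorem \ref{Tgroups} are only asymptotically multiplicative, which is what the MF property asks for. For the groups treated in \cite{LM} and \cite{MT}, those papers give true representations. We do not obtain that stronger conclusion in general.
\end{rem}

\begin{exm}
Let $\Gamma$ be the free group on two generators. Then $\pi_n$ may be replaced by the representation which has the same values on the generators. So Theorem \ref{Tgroups} gives pairs of unitary matrices which converge strongly to a pair of free Haar unitaries. Their existence is the theorem of \cite{HT}. In the present proof the only facts needed about $\Gamma$ are its residual finiteness, the positive definiteness of $e^{-t|s|}$ \cite{Ha}, and the UCT for $C_r^*(\Gamma)$, which in this case already follows from \cite{Cu}.

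By (1) of Corollary \ref{Cexamples}, $C_r^*(\Gamma)$ is MF when $\Gamma$ is the fundamental group of any complete real or complex hyperbolic manifold, of any dimension. By (2), the same holds for $SL_2(\Z[1/p])$, for the Hilbert modular groups, and for $SL_2(\Q)$.
\end{exm}

\begin{thebibliography}{99}

\bibitem{Bl} B. Blackadar, \emph{$K$-theory for operator algebras}, second edition, Cambridge University Press, 1998.

\bibitem{BK} B. Blackadar and E. Kirchberg, \emph{Generalized inductive limits of finite-dimensional $C^*$-algebras}, Math. Ann. 307 (1997).

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{CCJJV} P.-A. Cherix, M. Cowling, P. Jolissaint, P. Julg and A. Valette, \emph{Groups with the Haagerup property}, Birkh\"auser, 2001.

\bibitem{CH} A. Connes and N. Higson, \emph{D\'eformations, morphismes asymptotiques et $K$-th\'eorie bivariante}, C. R. Acad. Sci. Paris 311 (1990).

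\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem{Cu} J. Cuntz, \emph{$K$-theoretic amenability for discrete groups}, J. Reine Angew. Math. 344 (1983).

\bibitem{FH} J. Faraut and K. Harzallah, \emph{Distances hilbertiennes invariantes sur un espace homog\`ene}, Ann. Inst. Fourier 24 (1974).

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FL} X. Fu and H. Lin, \emph{Tracial approximation in simple $C^*$-algebras}, arXiv preprint, April 2020.

\bibitem{Ga} J. Gabe, \emph{Quasidiagonal traces on exact $C^*$-algebras}, J. Funct. Anal. 272 (2017).

\bibitem{GKMP} D. Gao, S. Kunnawalkam Elayavalli, A. Manzoor and G. Patchell, \emph{A new source of purely finite matricial fields}, preprint, 2026.

\bibitem{Ha} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979).

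\bibitem{HT} U. Haagerup and S. Thorbj\o rnsen, \emph{A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. 162 (2005).

\bibitem{HK} N. Higson and G. Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001).

\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, \emph{$\mathrm{MIP}^*=\mathrm{RE}$}, arXiv:2001.04383.

\bibitem{Ka} G. Kasparov, \emph{Hilbert $C^*$-modules: theorems of Stinespring and Voiculescu}, J. Operator Theory 4 (1980).

\bibitem{KR} E. Kirchberg and M. R\o rdam, \emph{Central sequence $C^*$-algebras and tensorial absorption of the Jiang--Su algebra}, J. Reine Angew. Math. 695 (2014).

\bibitem{LM} L. Louder and M. Magee, \emph{Strongly convergent unitary representations of limit groups}, J. Funct. Anal. 288 (2025).

\bibitem{Ma} M. Magee, \emph{Strong convergence of unitary and permutation representations of groups}, arXiv preprint, 2025.

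\bibitem{MT} M. Magee and J. Thomas, \emph{Strongly convergent unitary representations of right-angled Artin groups}, arXiv preprint, 2023.

\bibitem{MS} H. Matui and Y. Sato, \emph{Strict comparison and $\mathcal Z$-absorption of nuclear $C^*$-algebras}, Acta Math. 209 (2012).

\bibitem{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006).

\bibitem{NR} G. Niblo and L. Reeves, \emph{Groups acting on CAT(0) cube complexes}, Geom. Topol. 1 (1997).

\bibitem{Py} P. Py, \emph{Coxeter groups and K\"ahler groups}, Math. Proc. Cambridge Philos. Soc. 155 (2013).

\bibitem{RaS} T. Rainone and C. Schafhauser, \emph{Crossed products of nuclear $C^*$-algebras and their traces}, Adv. Math. 347 (2019).

\bibitem{RS} J. Rosenberg and C. Schochet, \emph{The K\"unneth theorem and the universal coefficient theorem for Kasparov's generalized $K$-functor}, Duke Math. J. 55 (1987).

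\bibitem{Sc1} C. Schafhauser, \emph{A new proof of the Tikuisis--White--Winter theorem}, J. Reine Angew. Math. 759 (2020).

\bibitem{Sc2} C. Schafhauser, \emph{Finite-dimensional approximations of certain amalgamated free products of groups}, arXiv preprint, 2023.

\bibitem{Sh} T. Shulman, \emph{Homotopy lifting, asymptotic homomorphisms, and traces}, arXiv preprint, 2023.

\bibitem{Sk} G. Skandalis, \emph{Some remarks on Kasparov theory}, J. Funct. Anal. 56 (1984).

\bibitem{Th} K. Thomsen, \emph{All extensions of $C_r^*(\mathbb F_n)$ are semi-invertible}, Math. Ann. 342 (2008).

\bibitem{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. 185 (2017).

\bibitem{Vo91} D. Voiculescu, \emph{A note on quasi-diagonal $C^*$-algebras and homotopy}, Duke Math. J. 62 (1991).

\bibitem{Vo93} D. Voiculescu, \emph{Around quasidiagonal operators}, Integral Equations Operator Theory 17 (1993).

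\end{thebibliography}

\end{document}
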